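\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Transversality for dispersion relations]{Thom transversality for dispersion relations of discrete periodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Do, Kuchment and Sottile asked whether all critical points of the dispersion relation of a discrete periodic operator are non-degenerate for generic values of its parameters. This fails for some small unit cells, and positive answers have been confined to special graphs.

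We prove that the answer is positive for every connected periodic graph, in every dimension $d\ge2$, once the period lattice has no short vector. It is enough to vary the potential alone, with arbitrary fixed hopping. At non-zero energies it is also enough to vary the edge weights of a divergence type operator alone. The result covers all critical points, real and complex, and holds outside a proper algebraic subset of the parameters.

It is a special case of a transversality theorem for jets of any fixed order: locally, a change of the potential imitates an arbitrary change of the operator. Band crossings therefore have the codimension predicted by von Neumann and Wigner. The generic complex Bloch variety is smooth for $d=2$ and has only ordinary double points for $d=3$. The generic propagator decays from $\ell^1$ to $\ell^\infty$ at least as fast as $|t|^{-3/4}$ for $d=2$ and $|t|^{-1}$ for $d=3$.
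\end{abstract}
\maketitle

\section{Introduction}

\subsection{Dispersion relation and spectrum}
Let $\G$ be a connected graph without loops or multiple edges. Suppose that $\Z^d$, $d\ge2$, acts freely on $\G$ with finitely many orbits of vertices and edges. A \textbf{hopping matrix} is a real symmetric periodic matrix $A$, indexed by the vertices, whose off-diagonal entry $A_{xy}$ is non-zero exactly when $x\sim y$. We study two families of operators:
\begin{equation}\label{E:families}
H_V=A+V,\qquad L_\alpha f(x)=\sum_{e=(x,y)}\alpha(e)\,(f(x)-f(y)).
\end{equation}
In the \textbf{Schr\"odinger operator} $H_V$ the matrix $A$ is fixed, and the only parameter is the periodic potential $V$. In the \textbf{divergence type operator} $L_\alpha$ the only parameter is the periodic edge weight $\alpha$.

Let $H$ be either operator. On functions with $f(x+\gamma)=z^\gamma f(x)$, where $z=e^{ik}\in(\C^*)^d$, it acts by a finite matrix $H(z)$. The complex \textbf{dispersion relation}, or \textbf{Bloch variety}, is the hypersurface
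\[
\cB=\{(z,\lambda):\ \Delta(z,\lambda):=\det(H(z)-\lambda)=0\}.
\]
Its \textbf{singular points} are those where $d\Delta=0$. The $2^d$ points with $z=z^{-1}$ are called \textbf{corners}. For real parameters, the part of $\cB$ with real $k$ consists of the graphs of the band functions $\lambda_j(k)$, whose ranges make up the spectrum. The critical points and crossings of these functions govern effective masses, the singularities of the density of states, and wave propagation; see \cite{Ku,SS}.

\subsection{The genericity problem}
The spectral edge conjecture predicts that band functions are generically non-degenerate at the edges of the spectrum. For continuous Schr\"odinger operators it was recently proved by Tao and Yang \cite{TY}, after partial results in \cite{KR,FK,PS}.

For discrete operators, Do, Kuchment and Sottile \cite{DKS} posed a stronger question: are \emph{all} critical points of the dispersion relation non-degenerate outside a proper algebraic subset of the parameters? They showed that degeneracy is either generic or exceptional, and they settled the question for $L_\alpha$ on a two-atomic $\Z^2$-periodic graph. They also suggested that the known failures are due to a shortage of parameters.

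Some hypothesis is necessary, as the examples in \cite{FK,BK} show. The positive results known to us concern particular graphs. Gieseker, Kn\"orrer and Trubowitz \cite{GKT} analyzed the generic Bloch variety for the square lattice when the two periods are distinct odd primes. Faust and Sottile treated further $\Z^2$-periodic graphs by counting complex critical points \cite{FS1}, and verified the spectral edge conjecture for two infinite families of graphs \cite{FS2}. The discriminant of the problem is studied in \cite{RST}. For the lattice $\Z^d$, Liu \cite{Liu} bounded the dimension of extremal level sets. For general graphs one knows generic absence of flat bands \cite{FaK}, and there are results on generic irreducibility \cite{FaL}.

\subsection{Main results}
Our only hypothesis is that the graph looks like a continuum at the scale of its period.

\begin{definition}\label{D:mesh}
The graph $\G$ has \textbf{mesh at most $\eps$} if its vertices can be placed in $\R^d$, with $\Z^d$ acting by translations, so that:
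\begin{itemize}
\item every edge has length at most $\eps$;
\item every closed ball of radius $\eps$ contains a vertex;
\item any two vertices are joined by a path lying within distance $\eps$ of the segment between them.
\end{itemize}
\end{definition}

Throughout, \textbf{generic} means outside the zero set of a non-zero polynomial in the parameters. Generic statements thus hold for an open dense set of real parameters of full measure.

\begin{theorem}\label{T:main}
For every $d\ge2$ there is $\eps_d>0$ with the following property. Let $\G$ have mesh at most $\eps_d$. Let $H=H_V$ with any hopping matrix and generic $V$, or let $H=L_\alpha$ with generic $\alpha$. In the second case, remove the points with $\lambda=0$ from $\cB$. Then:
\begin{enumerate}
\item The function $\lambda$ has finitely many critical points on the non-singular part of $\cB$. Each of them is a simple eigenvalue and is non-degenerate.
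\item If $(z,\lambda)$ and $(z',\lambda)$ are both such critical points, then $z'=z^{\pm1}$.
\item The singular points of $\cB$ are exactly those where $m:=\dim\ker(H(z)-\lambda)\ge2$. None lies over a corner. At each of them the map $(z,\lambda)\mapsto H(z)-\lambda$ is transversal to the manifold of matrices of corank $m$. Hence the points with a given $m\ge2$ form a manifold of dimension $d+1-m^2$, possibly empty.
\end{enumerate}
In particular, $\cB$ is non-singular if $d=2$, and its only singularities are finitely many ordinary double points if $d=3$.
\end{theorem}

For positive weights, the only point of the Bloch variety of $L_\alpha$ with real $k$ and $\lambda=0$ lies over $z=1$. It is well known to be a simple non-degenerate minimum. So nothing is lost on the real torus.

\begin{corollary}\label{C:lattice}
For every connected $\Z^d$-periodic graph there is $R$ such that the conclusions of Theorem \ref{T:main} hold for every full-rank period lattice $\Lambda\subset\Z^d$ that has no non-zero vector shorter than $R$. This applies to the standard discrete Schr\"odinger operator on $\Z^d$.
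\end{corollary}

Control of higher jets gives dispersive estimates.

\begin{theorem}\label{T:decay}
Let $d=2$ or $3$, and let $\G$ have mesh at most $\eps_d$. For $H=H_V$ with generic real $V$, and for $H=L_\alpha$ with generic positive $\alpha$,
\[
\|e^{-itH}\|_{\ell^1\to\ell^\infty}\le C(1+|t|)^{-\sigma_d},\qquad \sigma_2=3/4,\quad \sigma_3=1.
\]
\end{theorem}

The exponent for the free lattice is $d/3$ \cite{SK}. In the plane, a generic potential with long periods thus gives faster decay than no potential. For periodic potentials in dimension one, see \cite{DFY}.

Both theorems follow from Theorem \ref{T:versal} below, a jet version of the transversality hypothesis of Arnold \cite{Ar,CdV1}. Its proof starts from a simple observation. On a variety of potentials of codimension $s$, the values at all but $s$ vertices are free. We show that these free values can imitate any operator attached to a small set containing the remaining vertices.

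Three ingredients come from elsewhere. Degenerating an operator on a graph to an operator on a minor of the graph is an idea of Colin de Verdi\`ere \cite{CdV2}. Crossings are removed from a planar network by a star--mesh transformation, in the spirit of Milton and Seppecher \cite{MS}. The network is connected to the remaining vertices by means of a min--max theorem for mixed matrices \cite{Mu}.

\subsection{The structure of the paper}
Section \ref{S:discrete} collects the elementary facts we need. The transversality theorem is stated in Section \ref{S:versal}. Theorems \ref{T:main} and \ref{T:decay} are deduced from it in Section \ref{S:appl}, and it is proved in Section \ref{S:proof}. Section \ref{S:degenerate} shows that, for graphs of large mesh, adding parameters can destroy genericity. Section \ref{S:remarks} contains final remarks.

\section{Description of the discrete case}\label{S:discrete}

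\subsection{Graphs of small mesh}\label{SS:mesh}
Place any connected periodic graph periodically in $\R^d$. The conditions of Definition \ref{D:mesh} then hold with some finite $\eps$. For the third one, follow the segment in bounded steps, and note that there are finitely many orbits of pairs of vertices at bounded distance.

If $\Lambda$ has no non-zero vector shorter than $R$, the linear map that takes a reduced basis of $\Lambda$ to the standard basis has norm at most $C_d/R$. As a $\Lambda$-periodic graph, $\G$ therefore has mesh $O(1/R)$. So Corollary \ref{C:lattice} follows from Theorem \ref{T:main}.

Let $\G$ have mesh at most $\eps$, and let $K\subset\R^d$ be compact and connected. Any two vertices within $\eps$ of $K$ are linked by a chain of such vertices with steps at most $3\eps$. Hence all of them lie in one component of the subgraph induced on the vertices within $4\eps$ of $K$. We denote this component by $[K]$. If $K$ meets $K'$, then $[K]$ meets $[K']$. An edge whose segment meets $K$ has its ends in $[K]$.

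\subsection{Two pencils}
For a matrix $M$ of functions of $(z,\lambda)$, put
\[
M^\dagger(z,\lambda)=M(z^{-1},\lambda)^{T}.
\]
Symmetry of $A$ means that its Floquet matrix satisfies $A^\dagger=A$. Let $n$ be the number of vertex orbits, and identify $V\in\C^n$ with a diagonal matrix. We consider the pencils
\begin{equation}\label{E:pencils}
\cH=A(z)+V-\lambda\qquad\text{and}\qquad \cH=A(z)-\lambda V .
\end{equation}
For the second pencil we always assume that $\lambda\ne0$ and that all $A_{xx}$ are non-zero.

The second pencil describes $L_\alpha$. Orient the edges periodically and let $\mathsf C$ be the coboundary operator, so that $L_\alpha=\mathsf C^\dagger\alpha\mathsf C$. The matrix $A=\mathsf C\mathsf C^\dagger$ is a hopping matrix on the line graph of $\G$, with diagonal entries $2$. Placing its vertices at the midpoints of the edges shows that the line graph has mesh at most $2\eps$. With $V=\alpha^{-1}$, the matrices $L_\alpha-\lambda$ and $\lambda^{-1}(A-\lambda V)$ are the two Schur complements of
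\[
\begin{pmatrix}-\lambda&\mathsf C^\dagger\\ \mathsf C&-V\end{pmatrix}.
\]
For $\lambda\neq0$ they therefore have the same corank and the same determinant up to a non-vanishing factor. They also have the same transversality to the manifolds of fixed corank. From now on we work with \eqref{E:pencils} and write $\Delta=\det\cH$.

\section{The transversality theorem}\label{S:versal}

Fix an energy $\lambda_0$, multipliers $z_1,\dots,z_p\in(\C^*)^d$, not necessarily distinct, and an integer $r\ge0$. Let $\cR$ be the algebra of \textbf{$r$-jets} at the points $(z_i^{\pm1},\lambda_0)$. It is the quotient of $\C[z^{\pm1},\lambda]$ by the ideal of functions whose Taylor expansions at these points vanish through order $r$. It is finite dimensional and carries the involution $\dagger$.

A matrix over $\cR$ is invertible, or left invertible, exactly when its values at these points are. We write $\Sym_n(\cR)$ for the vector space of $n\times n$ matrices $J$ over $\cR$ with $J^\dagger=J$.

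\begin{definition}
The pencil $\cH$ is \textbf{versal to order $r$} at $(z_1,\dots,z_p;\lambda_0;V)$ if every $J\in\Sym_n(\cR)$ can be written as
\begin{equation}\label{E:versal}
J=(\partial_V\cH)\dot V+P^\dagger\cH+\cH P,
\end{equation}
with $\dot V\in\C^n$ and an $n\times n$ matrix $P$ over $\cR$.
\end{definition}

The last two terms in \eqref{E:versal} come from changes of basis, which leave the Bloch variety unchanged. We call them \textbf{trivial}. Thus versality says that any symmetric perturbation, with hopping of any range, is infinitesimally equivalent to order $r$ to a change of $V$.

\begin{theorem}\label{T:versal}
Fix $d\ge2$, $p\ge1$ and $r,c\ge0$. There is $\eps>0$ such that the following holds for both pencils \eqref{E:pencils}, for every graph of mesh at most $\eps$ and every hopping matrix.
\begin{enumerate}
\item For generic $V$, the pencil is versal to order $r$ at all $z_1,\dots,z_p$ and all $\lambda_0$.
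\item For $V$ outside an algebraic set of codimension greater than $c$, it is versal to order $r$ at all $z_1,\dots,z_p$ and at every $\lambda_0$ for which the equation $\cH u=0$ on $\G$ has no non-zero finitely supported solution.
\end{enumerate}
\end{theorem}

On the standard lattice $\Z^d$ there are no finitely supported solutions, as one sees at a vertex of the support with largest first coordinate. There, versality fails only in arbitrarily high codimension as the periods grow.

\section{Critical points, crossings, and decay}\label{S:appl}

Apply Theorem \ref{T:versal}(1) with $p=2$, $r=4$, and let $\eps_d$ be half of the resulting $\eps$. Restrict $V$ to the resulting Zariski open set. All loci in this section are constructible. Hence a locus of dimension less than $n$ is avoided by generic $V$.

\begin{lemma}\label{L:jets}
Suppose that $\cH$ is versal and has corank one at the points $(z_i,\lambda_0)$. Then every $f\in\cR$ with $f^\dagger=f$ has the form $(\partial_V\Delta)\dot V+g\Delta$ with $g\in\cR$.

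Suppose also that $\lambda_0$ is a simple eigenvalue at these points, and that $z_i\ne z_j^{\pm1}$ for $i\ne j$. Then the map sending $V$ to the $r$-jets of the corresponding functions $\lambda(k)$ at $z_1,\dots,z_p$ is a submersion. At a corner, the target is the space of even jets.
\end{lemma}

\begin{proof}
The adjugate matrix $\adj\cH$ vanishes at none of the points. So $\tr(\adj\cH\cdot J_0)=1$ for some matrix $J_0$ over $\cR$. Apply \eqref{E:versal} to $J=\frac12f(J_0+J_0^\dagger)$, multiply by $\adj\cH$, and take the trace. This gives the first claim.

For the second, restrict to $\cB$ and use $\partial_V\lambda=-\partial_V\Delta/\partial_\lambda\Delta$. The condition $f^\dagger=f$ places no restriction on the jet of $f$ at a non-corner. At a corner it makes the jet even in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We begin with (3). Away from the corners, the value of \eqref{E:versal} at the point shows that $V\mapsto\cH(z,\lambda;V)$ is transversal to the matrices of corank $m$. These have codimension $m^2$. By generic smoothness, the map $(z,\lambda)\mapsto\cH$ is then transversal to them for generic $V$.

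At a corner the same argument applies within symmetric matrices. The codimension is now $m(m+1)/2$, and the only variable besides $V$ is $\lambda$. So $m\ge2$ does not occur for generic $V$.

Points of corank at least two are always singular. At a singular point of corank one, multiples of $\Delta$ have zero $1$-jet. By Lemma \ref{L:jets}, the equations $\Delta=0$, $d\Delta=0$ then impose $d+2$ independent conditions on the $n+d+1$ variables $(V,z,\lambda)$. At a corner, the equations $\Delta=\partial_\lambda\Delta=0$ impose two independent conditions on $(V,\lambda)$. Both loci have dimension less than $n$, which proves (3). If $d=3$ and $m=2$, transversality makes the entries of a local $2\times2$ Schur complement into coordinates. The singularity is therefore an ordinary double point.

At a non-singular critical point of $\lambda$ we have $\partial_\lambda\Delta\ne0$, so the eigenvalue is simple. By Lemma \ref{L:jets}, the vanishing of the gradient and of the Hessian determinant defines a set of codimension $d+1$ in the $n+d$ variables $(V,k)$, away from the corners. At a corner, the vanishing of the Hessian determinant has codimension one in $V$. So for generic $V$ all critical points are non-degenerate. They form a discrete constructible set, which is finite. This proves (1).

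For (2), use Lemma \ref{L:jets} at two points. Each non-corner contributes $d$ variables and $d$ independent conditions. Equality of the two critical values is one more independent condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:decay}]
The matrix elements of $e^{-itH}$ are finite sums of integrals
\[
\int e^{i(k\cdot\gamma-t\lambda_j(k))}a_j(k)\,dk,\qquad\gamma\in\Z^d,
\]
where $a_j$ is an entry of the spectral projection. By compactness, it suffices to estimate them near each real $k_0$, uniformly in $\gamma$, for $t\ge1$.

Let the eigenvalue be simple at $k_0$. Unless $\gamma/t$ is close to $\nabla\lambda_j(k_0)$, the integral decays rapidly. Otherwise the phase is a small deformation of the germ $\lambda_j(k)-\nabla\lambda_j(k_0)\cdot k$. We use Duistermaat's estimate \cite[Section 4]{Du}. If the germ has a singularity of type $A_1$, $A_2$, $A_3$ or $D_4$, the integral is $O(t^{-d/2+\beta})$ uniformly over the deformation, with $\beta=0$, $1/6$, $1/4$ or $1/3$ respectively.

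At corners the germ has type $A_1$, by Theorem \ref{T:main}. Elsewhere, by Lemma \ref{L:jets}, a generic $V$ avoids any given algebraic condition of codimension greater than $d$ on $4$-jets.

For $d=2$, the germs not of type $A_1$, $A_2$ or $A_3$ have codimension three. There are no crossings, so we obtain $t^{-3/4}$.

For $d=3$, a Hessian of rank at least two gives $t^{-1}$, by stationary phase in two variables. Among the remaining germs, those not of type $D_4$ have codimension four. Type $D_4$ gives $t^{-7/6}$.

It remains to consider a crossing for $d=3$. By Theorem \ref{T:main}(3), the two eigenvalues near it are $b_0(k)\pm|b(k)|$, where $b_0$ is smooth and $b$ is a local diffeomorphism to $\R^3$ with $b(k_0)=0$. The projections are smooth functions of $k$ and $b/|b|$. On a dyadic shell $|k-k_0|\asymp h$, put $k=k_0+h\kappa$. Up to terms that are affine in $\kappa$, the phase becomes $th\,(\pm|b'(k_0)\kappa|+O(h))$. For small $h$ the Hessian of the bracket has rank at least two, uniformly. The shell thus contributes $O(h^3(th)^{-1})$, and the sum over the shells is $O(t^{-1})$.
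\end{proof}

\section{Proof of Theorem \ref{T:versal}}\label{S:proof}

For fixed $\lambda_0$, put $v=V-\lambda_0$ for the first pencil and $v=-\lambda_0V$ for the second. Then
\begin{equation}\label{E:v}
\cH=A(z)+v-(\lambda-\lambda_0)\,\mathsf m,
\end{equation}
where $\mathsf m=1$ or $\mathsf m=V$ respectively. We use $v$ as the free parameter. Subscripts such as $A_{UX}$ denote blocks of a matrix.

\subsection{Localized solutions}

\begin{lemma}\label{L:path}
Let $U$ be a finite connected set of vertices of $\G$, let $o\in U$, and let $x\notin U$ be adjacent to $U$. Regard the $v_y$, $y\in U\setminus\{o\}$, as independent variables. Let $u$ be the function on $U$ with $u(o)=1$ and $(A_{UU}+v)u=0$ on $U\setminus\{o\}$. Then the rational function $A_{xU}u$ is not identically zero.
\end{lemma}

\begin{proof}
Expand in powers of the $1/v_y$. The terms of lowest degree correspond to the shortest paths from $o$ to $x$ through $U$. Each such path gives a non-zero multiple of the product of the $1/v_y$ over its inner vertices. A shortest path is determined by its set of vertices, so these terms do not cancel.
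\end{proof}

Call $v$ \textbf{localizing} if $(A+v)u=0$ has a non-zero solution on $\G$ supported in an axis-parallel cube of side $1-3\eps$.

\begin{lemma}\label{L:local}
The localizing $v$ form a constructible set of codimension at least two.
\end{lemma}

\begin{proof}
Up to translation there are finitely many possible supports $U$. The vertices of each $U$ lie in distinct orbits. Every component $U'$ of $U$ satisfies $\det(A_{U'U'}+v)=0$. If there are two components, we have two non-trivial equations in disjoint sets of variables.

Let $U$ be connected, and suppose that a solution with support $U$ exists for generic $v$ on an irreducible hypersurface. This hypersurface is a component of $\{\det(A_{UU}+v)=0\}$. Its equation therefore involves some $v_o$ with $o\in U$, and the other coordinates are independent on it. The solution is then a multiple of the function $u$ of Lemma \ref{L:path}. That lemma shows that the equation fails at any vertex outside $U$ adjacent to $U$, a contradiction.
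\end{proof}

\subsection{Reduction to a fixed point of the Bloch variety}

\begin{proposition}\label{P:codim}
Fix $d,p,r$ and $s\ge1$, and let the mesh be sufficiently small in terms of these numbers. For any fixed $z_1,\dots,z_p,\lambda_0$, the set of non-localizing $v$ at which $\cH$ is not versal to order $r$ has codimension greater than $s$.
\end{proposition}

Theorem \ref{T:versal} follows by taking $s=c+pd+1$. Indeed, consider the tuples $(z_1,\dots,z_p;\lambda_0;V)$ at which $v$ is not localizing and versality fails. They form a constructible set, since $J$ and $P$ in \eqref{E:versal} can be represented by Laurent polynomials of bounded degree. By Proposition \ref{P:codim}, this set has dimension less than $n-s+pd+1=n-c$. This gives (2). By Lemma \ref{L:local}, the potentials $V$ for which $v$ is localizing for some $\lambda_0$ form a set of dimension at most $n-1$. This gives (1).

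The rest of this section proves Proposition \ref{P:codim}.

\subsection{A universal network}\label{SS:network}
We first fix a drawing on the torus $\R^d/\Z^d$ that does not depend on $\G$. Put $\delta=1/(2s+2)$, and consider the cubes
\[
\cQ_0=[\delta,1-\delta]^d\ \subset\ \cQ=[\delta/2,1-\delta/2]^d .
\]
Choose $s+1$ \textbf{rings}, that is, disjoint boundaries of concentric cubes lying strictly between $\cQ_0$ and $\partial\cQ$. The rings are connected because $d\geq2$. Choose $s+1$ \textbf{spokes}, that is, disjoint parallel segments that start in $\cQ_0$ and end just outside $\cQ$. Their outer ends are the \textbf{terminals}. We denote the set of terminals by $T$.

A \textbf{network} is a finite graph without loops, embedded piecewise linearly in the complement of $\cQ$. Its vertex set contains $T$, and it meets the spokes only in $T$. Lift its vertices to $\R^d$, using the spokes to lift the terminals. Each oriented edge $e$ then has a displacement $\gamma(e)\in\Z^d$.

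Put $\mu=\lambda-\lambda_0$, and let $E_{ab}$ denote the matrix units. For a diagonal matrix $N$, consider the matrices
\begin{equation}\label{E:symbol}
\cL=\sum_{e=(a,b)}w_e\bigl(z^{\gamma(e)}E_{ab}+z^{-\gamma(e)}E_{ba}\bigr)+\sum_a q_aE_{aa}-\mu N,
\end{equation}
with arbitrary complex $w_e$ and $q_a$. When the block of non-terminal vertices is invertible over $\cR$, we call the Schur complement of $\cL$ on $T$ a \textbf{response}.

\begin{lemma}\label{L:network}
There is a network, depending only on $d,p,r,s$, whose responses are Zariski dense in $\Sym_T(\cR)$ for every choice of $z_1,\dots,z_p,\lambda_0$ and every invertible $N$.
\end{lemma}

\begin{proof}
Multiplying the row and column of a non-terminal vertex $o$ by a non-zero constant does not change the response. We may therefore give $N_{oo}$ any non-zero value. Since we take the closure of the set of responses, we may also give it the value zero.

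Let $g=2p(r+1)$. Polynomials of degree at most $g$ in $z$ interpolate arbitrary $r$-jets at any $2p$ distinct points. The functions $(\mu-j)^{-1}$, $1\le j\le r+1$, span the $r$-jets in $\mu$ at $0$. Hence $\Sym_T(\cR)$ is spanned by the matrices
\begin{equation}\label{E:span}
\frac{z^\gamma E_{ab}+z^{-\gamma}E_{ba}}{\mu-j},\qquad a,b\in T,\quad |\gamma|_\infty\le g,\quad 1\le j\le r+1 .
\end{equation}
For each quadruple $(a,b,\gamma,j)$, introduce a vertex with diagonal entry $j-\mu$. Join it to $a$ and $b$ by edges with weights $w,w'$ and total displacement $\gamma$. Eliminating this vertex adds
\[
(\mu-j)^{-1}\bigl(w^2E_{aa}+w'^2E_{bb}+ww'(z^\gamma E_{ab}+z^{-\gamma}E_{ba})\bigr)
\]
to the response. The quadruple $(a,a,0,j)$ contributes an arbitrary multiple of $E_{aa}/(\mu-j)$, so it can absorb the first two terms coming from all the others. Thus every element of $\Sym_T(\cR)$ is a response of this graph.

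It remains to embed the graph. The complement of $\cQ$ and the spokes is connected, and it contains loops of every displacement. For $d\ge3$, a drawing in general position is an embedding. For $d=2$ it has finitely many simple crossings, which we remove by two moves. Each move adds a vertex with $N_{oo}=0$ and diagonal entry $1$. Eliminating that vertex restores the previous matrix, after an adjustment of the $q_a$.

First, an edge of weight $w$ can be subdivided into two edges with weights $-w$ and $1$. So we may assume that each crossing is formed by edges $a_1a_3$ and $a_2a_4$ that lie in a small disc, with the four ends distinct and in cyclic order on its boundary. Let their weights be $w$ and $w'$.

Second, delete these two edges. Put a new vertex at the crossing, and join it to $a_1,\dots,a_4$ with weights
\[
(y_1,y_2,y_3,y_4)=(-w,-w',1,1).
\]
Join consecutive ends $a_i,a_{i+1}$ along the boundary of the disc with weight $y_iy_{i+1}$. Eliminating the center subtracts $y_iy_j$ from the entry $(a_i,a_j)$. This cancels the four boundary edges and restores the two crossing edges.
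\end{proof}

We fix this network. In what follows, $\eps$ is small compared with all distances between disjoint parts of the drawing. The drawing may be translated arbitrarily on the torus.

\subsection{Finding the network in the graph}\label{SS:embed}
We now select some vertices of the quotient graph $\G/\Z^d$. Cut each edge of the network into three arcs. Do the same with the part of each spoke outside $\cQ$.

For a spoke with terminal $a$, let $\sigma_a$ be its part from $\cQ_0$ up to the middle arc. Let $\Omega_0$ consist of all vertices in $\cQ$ together with the sets $[\sigma_a]$. For a vertex $a$ of the network, let $U_a=[K_a]$, where $K_a$ is the union of the end arcs at $a$. The connected sets $U_a$ are the \textbf{nodes}. The nodes and $\Omega_0$ are pairwise non-adjacent.

Let $K$ be the middle arc of an edge $e=(a,b)$. Take a shortest path from $U_a$ to $U_b$ with inner vertices in $[K]$. Call its first inner vertex $x_e$ a \textbf{link}, and add its other inner vertices to $U_b$.

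For the middle arc of a spoke, take in the same way a shortest path from $\Omega_0$ to $U_a$, and add all its inner vertices to $U_a$. Call the first of them the \textbf{port} $o_a$. We identify the set of ports with $T$. In each non-terminal node choose any vertex $o_a$. We call $o_a$ the \textbf{root} of $U_a$ in both cases.

By minimality of the paths and the separation of the arcs, we have:
\begin{itemize}
\item The nodes are connected and pairwise non-adjacent.
\item The link $x_e$ is adjacent to the nodes at the ends of $e$, and to no selected vertex outside these two nodes.
\item The ports are the only selected vertices outside $\Omega_0$ that are adjacent to $\Omega_0$. The set $[\sigma_a]\cup\{o_a\}$ is connected.
\end{itemize}
Each node lies near a tree in the torus, and $\Omega_0$ lies near the cube with its spokes. So we may choose orbit representatives such that, among the selected vertices, $z$ occurs only in the entries at the links. The link $x_e$ then carries the displacement $\gamma(e)$. A change of representatives conjugates $\cH$ by a diagonal matrix of monomials and does not affect versality.

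\begin{lemma}\label{L:realize}
Let $F$ be the Schur complement on the ports of the block of $\cH$ formed by the nodes and links. As $v$ varies on the nodes and links, $F$ takes a Zariski dense set of values in $\Sym_T(\cR)$.
\end{lemma}

\begin{proof}
Fix generic values of $v$ on $U_a\setminus\{o_a\}$. Let $u_a$ be the function of Lemma \ref{L:path} for the node $U_a$ with root $o_a$. By that lemma, $h_{ea}:=A_{x_eU_a}u_a$ is non-zero for each link $x_e$ adjacent to $U_a$; here the monomial in $z$ is omitted. Let $v_a^0$ be the value of $v$ at $o_a$ for which $(A_{U_aU_a}+v)u_a=0$ holds at the root as well. For these values put
\[
N_{aa}=\sum_{y\in U_a}\mathsf m_y\,u_a(y)^2 .
\]
This number is generically non-zero. Indeed, for the second pencil it equals $\lambda_0^{-1}u_a^TA_{U_aU_a}u_a$. As $v\to\infty$ on $U_a\setminus\{o_a\}$, the function $u_a$ tends to the indicator of $o_a$. So $N_{aa}$ tends to $1$ for the first pencil and to $A_{o_ao_a}/\lambda_0$ for the second.

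Now introduce a small parameter $\eta$ and put
\[
v_{o_a}=v_a^0+\eta\theta_a,\qquad v_{x_e}=(\eta\kappa_e)^{-1},\qquad \lambda=\lambda_0+\eta\mu,
\]
where $\theta_a$ and $\kappa_e\ne0$ are arbitrary. By \eqref{E:v}, the inverse of the diagonal entry at $x_e$ is $\eta\kappa_e+O(\eta^2)$. Eliminate the links, and then the vertices of the nodes other than the roots. Since $u_a$ is a null vector of the unperturbed block of $U_a$, the Schur complement on the roots is $\eta\cL+O(\eta^2)$. Here $\cL$ has the form \eqref{E:symbol}, with the matrix $N$ above and
\[
w_e=-\kappa_eh_{ea}h_{eb},\qquad q_a=\theta_a-\sum_{e\ni a}\kappa_eh_{ea}^2 .
\]
These coefficients are arbitrary, except that $w_e\ne0$. Thus $\eta^{-1}F(z,\lambda_0+\eta\mu)$ can be made to converge to any response with non-zero weights. Such responses are dense, by Lemma \ref{L:network}.

The substitution $F\mapsto\eta^{-1}F(z,\lambda_0+\eta\mu)$ is a linear automorphism of $\Sym_T(\cR)$. It is diagonal in a suitable basis, with powers of $\eta$ on the diagonal. Suppose a non-zero polynomial vanished on all values of $F$. Transform it by this automorphism and take the coefficient of the lowest power of $\eta$. The result is a non-zero polynomial that vanishes on all responses, a contradiction.
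\end{proof}

\subsection{A minimal cut}\label{SS:cut}
Let $S$ be any set of at most $s$ vertex orbits. In each coordinate direction, the points of $S$ leave a gap of length at least $1/s>2\delta$. So we can translate the drawing until $S\subset\cQ_0$.

Put $\Omega=\Omega_0\cup T$. For $X\subset\Omega_0$ define
\[
\rho(X)=\rank A_{\Omega\setminus X,\,X}.
\]
Choose $X$ with $S\subset X\subset\Omega_0$ that minimizes $\rho$, and write $\rho=\rho(X)$. Then $\rho\le\rho(S)\le s$. Discarding the components of $X$ that miss $S$ does not increase the rank. So we may assume that every component of $X$ meets $S$.

\begin{lemma}\label{L:inside}
The set $X$ lies inside the outermost ring.
\end{lemma}

\begin{proof}
Otherwise $X$ contains a path from $S$ that crosses every ring $K$. Hence $X$ meets every $[K]$. If no $[K]$ is contained in $X$, then each of these $s+1$ connected sets contains an edge from $X$ to $\Omega\setminus X$. If some $[K]$ is contained in $X$, then $X$ meets each of the $s+1$ connected sets $[\sigma_a]\cup\{o_a\}$. Since $o_a\notin X$, each of them contains such an edge.

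In both cases the $s+1$ edges lie in pairwise non-adjacent sets. They give a non-singular diagonal submatrix of $A_{\Omega\setminus X,X}$ of size $s+1$. This contradicts $\rho\le s$.
\end{proof}

Let $O$ be the set of all vertex orbits outside $X$, and let $M=\Omega_0\setminus X$. By Lemma \ref{L:inside}, all neighbors of $X$ in $O$ lie in $M$. So the block $\cH_{OX}=A_{OX}$ is constant and has rank $\rho$. Factor it as
\[
A_{OX}=\iota\pi,\qquad \pi:\C^X\to\C^\rho\ \text{onto},\qquad \iota:\C^\rho\to\C^M\subset\C^O .
\]

\begin{lemma}\label{L:dominant}
The rational map $v|_O\mapsto G:=\iota^T\cH_{OO}^{-1}\iota\in\Sym_\rho(\cR)$ is dominant.
\end{lemma}

\begin{proof}
We use the K\"onig--Egerv\'ary theorem for mixed matrices \cite[Section 4.2]{Mu}. Let $Y$ be a numerical matrix with row set $I_0$ and column set $J_0$. Add independent indeterminates to some of its entries. The rank of the resulting matrix is the minimum of
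\[
\rank Y_{IJ}+|I_0\setminus I|+|J_0\setminus J|
\]
over all blocks $I\times J$ that contain no indeterminate.

Apply this to the block of $A+v$ with rows $T\cup M$ and columns $X\cup M$. The indeterminates are the $v_y$, $y\in M$. Enlarging $I$ or $J$ does not increase the expression above. So it suffices to consider
\[
I=T\cup(M\setminus M'),\qquad J=X\cup M',\qquad M'\subset M.
\]
The expression then equals $\rho(X\cup M')+|M|$. By the choice of $X$, its minimum is $\rho+|M|$.

Consequently, for generic $v|_M$, the Schur complement $-A_{TM}(A_{MM}+v)^{-1}\iota\pi$ of this block has rank $\rho$. Fix such values of $v|_M$. Then
\[
\Theta=A_{TM}\cH_{MM}^{-1}\iota
\]
is injective at $\lambda_0$. It does not depend on $z$, so it is left invertible over $\cR$.

Let $v$ tend to infinity at all vertices that were not selected in Section \ref{SS:embed}. This deletes those vertices, and $G$ tends to
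\[
\iota^T\cH_{MM}^{-1}\iota+\Theta^\dagger\bigl(F-A_{TM}\cH_{MM}^{-1}A_{MT}\bigr)^{-1}\Theta ,
\]
with $F$ as in Lemma \ref{L:realize}. By that lemma, the inverse in the middle takes a dense set of values in $\Sym_T(\cR)$. The linear map $J\mapsto\Theta^\dagger J\Theta$ sends $\Sym_T(\cR)$ onto $\Sym_\rho(\cR)$. Hence the closure of the set of values of $G$ is all of $\Sym_\rho(\cR)$.
\end{proof}

\subsection{Proof of Proposition \ref{P:codim}}
Suppose that the closure of the set in the proposition has an irreducible component $Z$ of codimension at most $s$. Then there is a set $S$ of at most $s$ vertex orbits such that the coordinates $v_y$, $y\notin S$, are algebraically independent on $Z$. Construct $X\supset S$ and $O$ as in Section \ref{SS:cut}.

The projection of $Z$ to $\C^O$ is dominant. By Lemma \ref{L:dominant}, we can therefore choose $v\in Z$ with the following properties:
\begin{itemize}
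\item $v$ is not localizing, and $\cH$ is not versal at $v$;
\item $\cH_{OO}$ is invertible over $\cR$;
\item the differential of $G$ with respect to $v|_O$ is surjective.
\end{itemize}
We show that the pencil is in fact versal at $v$.

The Schur complement of $\cH$ on $X$ is
\[
\cE=\cH_{XX}-\pi^TG\pi .
\]
We have $\cH=\Xi^\dagger(\cE\oplus\cH_{OO})\,\Xi$ with an invertible triangular matrix $\Xi$. Variations of $\Xi$ produce only trivial terms. Since $\cH_{OO}$ is invertible, every symmetric variation of $\cE\oplus\cH_{OO}$ with zero $XX$ block is trivial. It therefore suffices to represent each $J\in\Sym_X(\cR)$ as a variation of $\cE$ plus a term $P^\dagger\cE+\cE P$. By surjectivity of the differential of $G$, the variations of $\cE$ include all matrices $\pi^TJ'\pi$ with $J'\in\Sym_\rho(\cR)$.

Suppose that $\cE u=0$ and $\pi u=0$ at one of the points $(z_i^{\pm1},\lambda_0)$. Then $(A_{XX}+v)u=0$ and $A_{OX}u=0$. So $u$, extended by zero, solves $(A+v)u=0$ on $\G$ and is supported in $\cQ$. Since $v$ is not localizing, $u=0$.

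The column $\binom{\cE}{\pi}$ is thus left invertible over $\cR$, say $a\cE+b\pi=1$. For $J\in\Sym_X(\cR)$ we obtain
\[
J=(a\cE+b\pi)^\dagger J(a\cE+b\pi)=\pi^T(b^\dagger Jb)\pi+P^\dagger\cE+\cE P,
\]
where $P=a^\dagger Jb\pi+\frac12a^\dagger Ja\cE$. This is the required representation. The contradiction proves Proposition \ref{P:codim}, and with it Theorem \ref{T:versal}. \qed

\section{A degenerate graph}\label{S:degenerate}

It is conjectured in \cite[Section 3]{DKS} that enlarging the set of parameters cannot destroy generic non-degeneracy. Our results confirm this in the setting of Theorem \ref{T:main}. Consider an algebraic family in which the potential is free and the other parameters define hopping matrices on graphs of mesh at most $\eps_d$. The conclusions of that theorem hold for generic $V$ at each value of the other parameters. Their failure is a constructible condition, so they hold generically in the whole family.

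Without a bound on the mesh the conjecture is false. The following example uses the mechanism of Berkolaiko and Kha \cite{BK}. Take $d=3$ and
\[
H(z)=\begin{pmatrix}V_1+g(z)&f(z)\\ f(z^{-1})&V_2\end{pmatrix},
\]
where
\[
g=\sum_{j=1}^3w_j(z_j+z_j^{-1}),\qquad f=c_0+\sum_{j=1}^3c_jz_j .
\]
For real parameters and real $k$, the dispersion relation is
\[
(V_1+g-\lambda)(V_2-\lambda)=|f|^2 .
\]
In the family with $c_1=c_2=c_3=0$, the graph is connected as long as $c_0$ and the $w_j$ are non-zero. Both band functions are then functions of $g$ with positive derivative, so they are Morse functions.

Now let $c_1,c_2,c_3$ vary as well. If all $c_j$ are near $1$, then $f$ vanishes on a curve in the real torus. If also $|V_1-V_2|>\max|g|$, one band attains its extremum $V_2$ along this whole curve. So degeneracy occurs on an open set of parameters of the larger family.

\section{Conclusions and final remarks}\label{S:remarks}

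\begin{enumerate}
\item The intuition of \cite{DKS} that sufficiently many parameters force genericity is correct if they come from enlarging the unit cell in all directions. Passing to any sublattice without short vectors removes the degeneracies found in \cite{FK} and in Section \ref{S:degenerate}. The potential or the edge weights alone then suffice.

\item The statement about spectral edges is a by-product. Suppose that an endpoint of a gap were a multiple eigenvalue at some real $k$. The first-order perturbation matrix of this eigenvalue would be semidefinite, with the same sign, in the directions $\xi$ and $-\xi$. It would therefore vanish for all $\xi$, contrary to Theorem \ref{T:main}(3). So each edge is a simple non-degenerate extremum, attained only at $\pm k$.

\item Theorem \ref{T:versal} applies to jets of any fixed order at any fixed number of points of one Fermi variety. Other local questions, such as the generic order of contact of Fermi surfaces with their tangent planes, reduce in the same way to counting codimensions.

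\item The bound $\eps_d$ is effective and independent of the hopping matrix and of the vertex degrees, but we have not optimized it. Small unit cells, including the graph of \cite{DKS}, are not covered. It remains to determine exactly which period lattices give the conclusions of Theorem \ref{T:main} for the standard operator on $\Z^d$.

\item We have not treated magnetic hopping matrices, or the non-real points of the Bloch variety of $L_\alpha$ at $\lambda=0$.
\end{enumerate}

\end{document}
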